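\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\drr}{drr}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{MINIMAL DYNAMICS AND SUBHOMOGENEOUS APPROXIMATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha$ be a minimal homeomorphism of an infinite compact metric space $X$, let $A=C(X)\rtimes_\alpha\mathbb{Z}$, and let $A_y$ be the subalgebra obtained by breaking the orbit of a point $y$. Strung and Winter showed that tracial approximation by a class $\mathcal{S}$ passes from $A_y\otimes M_{q^\infty}$ to $A\otimes M_{q^\infty}$. We dispense with both the UHF algebra and the tracial error: $A$ itself is always an inductive limit of recursive subhomogeneous algebras, each obtained by attaching one circle to a building block of $A_y$. The ratio of dimension to matrix size tends to the mean dimension of $\alpha$, which is the least possible value. We also construct embeddings of $A$ into $A_y$ which approximate the identity on $A_y$. It follows that if $A$ has property (SP) and $\mathcal{S}$ is closed under corners, then $A$ is tracially approximately $\mathcal{S}$ if and only if $A_y$ is. The same holds after tensoring with $M_{q^\infty}$ or $\mathcal{Z}$, and an example shows that (SP) cannot be omitted.
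\end{abstract}

\maketitle

\section{Introduction}

A minimal homeomorphism $\alpha$ of an infinite compact metric space $X$ determines a simple nuclear $C^*$-algebra $A=C(X)\rtimes_\alpha\mathbb{Z}$. The most explicit descriptions of such algebras are as inductive limits of algebras of matrix-valued functions. Decompositions of this kind come from the work of Putnam for the Cantor set \cite{Put89,Put90} and of Elliott and Evans for irrational rotations \cite{EE}. For minimal diffeomorphisms of compact manifolds, Q.~Lin and Phillips obtained a decomposition into recursive subhomogeneous algebras; their long proof is outlined in \cite{QLP}. Whether $A$ is approximately subhomogeneous (ASH) for every minimal homeomorphism is a basic case of the open question whether all simple separable stably finite nuclear $C^*$-algebras are ASH, or at least have locally finite nuclear dimension (see \cite{EHSSTW}).

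In place of a decomposition of $A$, one usually works with the orbit-breaking subalgebra $A_y$, which is easily seen to be ASH, and transfers information from $A_y$ to $A$. H.~Lin and Phillips did so for tracial rank zero \cite{HLP}. Strung and Winter treated an arbitrary class $\mathcal{S}$ closed under unital hereditary subalgebras, at the price of a UHF tensor factor: if $A_y\otimes M_{q^\infty}$ is tracially approximately $\mathcal{S}$ (TA$\mathcal{S}$), then so is $A\otimes M_{q^\infty}$ \cite[Theorem~4.6]{SW}. The theory of large subalgebras \cite{Phi14} has since made it possible to transfer a number of individual properties without this factor; see \cite{ABP,AP,EFF,FF}.

Elliott, Niu, Santiago and Tikuisis showed that UHF stabilizations of $A$ are locally subhomogeneous, and classification then shows that $A\otimes\mathcal{Z}$ is ASH, where $\mathcal{Z}$ is the Jiang--Su algebra \cite{ENST,Lin}. This describes $A$ itself when $A$ is $\mathcal{Z}$-stable. That is the case when the mean dimension of $\alpha$ is zero \cite{EN17}, and by a recent theorem of OpenAI \cite{OAI} (see also \cite{EN26}) it is the case only then. For positive mean dimension, which occurs for instance in the examples of Giol and Kerr \cite{GK}, the approximation results known to us all allow an error that is large in norm and supported on a small part of the algebra \cite{EFF,Niu}. Thus Vaccaro \cite{Vac} works with a tracial version of locally finite nuclear dimension, remarking that he knows no straightforward proof of the norm version for crossed products.

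In this paper we pass from $A_y$ to $A$ with no tensor factor and no tracial error. Our main result, Theorem~\ref{thm:ASH}, says that \emph{for every minimal homeomorphism, $A$ is the closure of an increasing sequence of recursive subhomogeneous subalgebras, whose ratio of dimension to matrix size is asymptotically at most the mean dimension of $\alpha$}. Each of these algebras is a building block of $A_y$ with a single circle attached. The proof is elementary and uses no classification theory. By \cite{OAI}, the dimension bound is the best possible for every $\alpha$ (Corollary~\ref{cor:optimal}).

The same method gives a sharp form of the theorem of Strung and Winter. We show that $A$ embeds into $A_y$ by maps fixing any given building block of $A_y$ (Theorem~\ref{thm:retract}). This extends Putnam's embedding for Cantor systems \cite{Put89}, and implies that $A_y$ is independent of $y$ up to isomorphism. Now let $D$ be $\mathbb{C}$, $\mathcal{Z}$, $M_{q^\infty}$, or any other simple unital algebra with $D\cong D^{\otimes\infty}$. Theorem~\ref{thm:TAS} says that \emph{if $A\otimes D$ has property \textup{(SP)}, then $A\otimes D$ is \textup{TA}$\mathcal{S}$ if and only if $A_y\otimes D$ is \textup{TA}$\mathcal{S}$}. Property (SP) is automatic for $D=M_{q^\infty}$, and it cannot be omitted for $D=\mathbb{C}$ or $D=\mathcal{Z}$.

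Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:strategy} explains the method. The theorems are proved in Section~\ref{sec:main}. Section~\ref{sec:outlook} contains the consequences, the example, and some remaining questions.

\section{Preliminaries}\label{sec:prelim}

Classes of $C^*$-algebras are taken to be closed under isomorphism, and tensor products are minimal. We write $\mathcal{F}\subset_\epsilon B$ if $\dist(a,B)<\epsilon$ for all $a\in\mathcal{F}$.

\begin{definition}[cf.\ \cite{EN08,SW}]
Let $\mathcal{S}$ be a class of separable unital $C^*$-algebras. A simple unital $C^*$-algebra $B$ is TA$\mathcal{S}$ if, given a finite set $\mathcal{F}\subset B$, $\epsilon>0$ and a nonzero $c\in B_+$, one can find a subalgebra $S\subset B$ belonging to $\mathcal{S}$ whose unit $p$ satisfies
\begin{enumerate}
\item[(i)] $\|[p,a]\|<\epsilon$ for $a\in\mathcal{F}$,
\item[(ii)] $p\mathcal{F}p\subset_\epsilon S$,
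\item[(iii)] $1-p\precsim c$.
\end{enumerate}
\end{definition}

Here $\precsim$ is Cuntz subequivalence, so (iii) means that $1-p$ is equivalent to a projection in $\overline{cBc}$. For positive $a,b$ we shall use that $\|a-b\|<\epsilon$ implies $(a-\epsilon)_+\precsim b$, and that $a\precsim b$ implies that $(a-\epsilon)_+$ has the form $x^*bx$ \cite{Ror92}. If $\mathcal{S}$ is closed under unital hereditary subalgebras, then so is the class of TA$\mathcal{S}$ algebras \cite[Lemma~2.3]{EN08}. A $C^*$-algebra has \emph{property} (SP) if each of its nonzero hereditary subalgebras contains a nonzero projection.

A \emph{recursive subhomogeneous} (RSH) algebra \cite{Phi07} is the last term of a finite sequence of pullbacks
\[
B^{(0)}=0,\qquad B^{(l)}=B^{(l-1)}\oplus_{C(X_l^0,M_{n_l})}C(X_l,M_{n_l}).
\]
The \emph{base spaces} $X_l$ are compact and metrizable, $X_l^0\subset X_l$ is closed, and the pullback is formed using a unital $*$-homomorphism on the left and restriction on the right. We write $\drr(B)$ for the infimum of $\max_l\dim(X_l)/n_l$ over all such decompositions of $B$.

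Throughout, $X$ is an infinite compact metric space, $\alpha$ is a minimal homeomorphism of $X$, and $y\in X$. There are no periodic points and no isolated points, and orbits visit each nonempty open set with uniformly bounded gaps. Put
\[
A=C(X)\rtimes_\alpha\mathbb{Z},\qquad A_y=C^*\bigl(C(X),\,uC_0(X\setminus\{y\})\bigr),
\]
where $ugu^*=g\circ\alpha^{-1}$. Both algebras are simple (for $A_y$, see \cite[Proposition~2.5]{HLP}). For $x\in X$, a faithful representation $\pi_x$ of $A$ on $\ell^2(\mathbb{Z})$ is given on the standard basis by
\[
\pi_x(g)\xi_j=g(\alpha^jx)\xi_j,\qquad \pi_x(u)\xi_j=\xi_{j+1}.
\]
The projection onto the span of $\{\xi_j: j\ge1\}$ commutes with $\pi_y(A_y)$, and it commutes with $\pi_y(A)$ modulo compact operators. The Fredholm index of compressions therefore gives a homomorphism $\ind:K_1(A)\to\mathbb{Z}$ which vanishes on the image of $K_1(A_y)$ and has $\ind[u]=-1$.

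For a closed set $K\subset X$, let
\[
A[K]=\{a\in A: ga=ag=0\text{ for all }g\in C(X)\text{ vanishing on }K\}.
\]
This is a $C^*$-subalgebra, $uA[K]u^*=A[\alpha K]$, and $A[K]A[L]=0$ when $K\cap L=\emptyset$. A function which is constant on $K$ multiplies $A[K]$ by that constant. If $D$ is unital, we identify $A$ with $A\otimes1$ and define $(A\otimes D)[K]$ in the same way.

For a finite open cover $\mathcal{U}$, let $\mathcal{D}(\mathcal{U})$ be the least $m$ such that $\mathcal{U}$ has a finite open refinement in which no point lies in more than $m+1$ sets. The \emph{mean dimension} \cite{LW} is
\[
\mdim(\alpha)=\sup_{\mathcal{U}}\lim_{\ell\to\infty}\frac1\ell\,\mathcal{D}\Bigl(\bigvee_{j=0}^{\ell-1}\alpha^{-j}\mathcal{U}\Bigr).
\]
The system $(X,\alpha)$ has the uniform Rokhlin property (\cite{Niu}, building on \cite{Lind}). After cutting the towers into intervals, this takes the following form.
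\begin{enumerate}
\item[(R)] For all $\ell\in\mathbb{N}$ and $\gamma>0$ there is a closed set $Z$ such that $Z,\alpha Z,\dots,\alpha^{\ell-1}Z$ are disjoint and, for all sufficiently large $n$, every orbit segment of length $n$ has at most $\gamma n$ points outside their union.
\end{enumerate}

\section{Strategy}\label{sec:strategy}

Away from a small neighbourhood of $y$, the unitary $u$ agrees with a unitary $v$ in a subhomogeneous subalgebra $C\subset A_y$. So $u=vz$, with $z-1$ supported near $y$. If this support were so small that $C$ acted on it by constant matrices, then $C^*(C,z)$ would be $C$ with a circle attached. The difficulty is that shrinking the support of $z$ replaces $v$ by a new unitary $v'$, which forces us to enlarge $C$. Berg's technique \cite{Berg} lets us exchange $v'$ for $v$, provided that $v'v^*$ can be joined to $1$ by a path supported near $y$ whose length is bounded independently of $v'$. This plan goes back to Putnam \cite{Put90}, and it also underlies \cite{QLP}.

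The new point is a choice of $v$ for which such a path exists in every dimension. Take a function $f$ which vanishes near $y$ and equals $1$ outside a small set. We let $-v_f$ be the value at $1$ of the Sz.-Nagy--Foias characteristic function \cite{SF} of the nilpotent contraction $uf$. In an orbit representation, $v_f$ is a Hessenberg unitary of the kind familiar from orthogonal polynomials on the circle \cite[Chapter~4]{Sim}. The signs of its entries force $v_f+v_{f'}$ to be invertible for \emph{any} two choices $f$ and $f'$ (Lemma~\ref{lem:v}). Hence $v_{f'}v_f^*$ has a logarithm of norm at most $\pi$.

This already gives local approximation by subhomogeneous algebras. To obtain an inductive limit, we use only functions which are locally constant along the orbit of $y$. Berg's unitary can then be made to commute exactly with the previous building block (Lemma~\ref{lem:berg}). These functions are produced by a Baire category argument in the style of \cite{Lind}, which also controls the dimensions. Low-dimensional approximations of $A_y$ were used earlier in \cite{EN17}.

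For tracial approximation we follow \cite{HLP,SW} in looking for a large, approximately central projection in $A_y$. It is now enough to cover the support of $z$ by one small projection and to remove the tower below it. No cancellation or strict comparison is needed.

\section{Main Results}\label{sec:main}

\begin{lemma}\label{lem:h}
There are continuous functions $h_1,h_2,\ldots:X\to[0,1]$ such that:
\begin{enumerate}
\item[\textup{(i)}] the $h_i$ separate the points of $X$;
\item[\textup{(ii)}] each $h_i$ is constant near each point of the orbit of $y$;
\item[\textup{(iii)}] given $k\in\mathbb{N}$ and $d>\mdim(\alpha)$, for all sufficiently large $n$ and all $x\in X$, at most $dn$ of the numbers $h_i(\alpha^jx)$, $1\le i\le k$, $0\le j<n$, are irrational.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q\subset[0,1]$ be the Cantor set of sums $\sum_{l\ge1}\varepsilon_l2^{-l^2}$ with $\varepsilon_l\in\{0,1\}$. Let $\chi:\mathbb{R}\to[0,1]$ be the continuous nondecreasing function taking such a sum to $\sum_l\varepsilon_l2^{-l}$. Off $Q$, the function $\chi$ is locally constant and rational. We shall put $h_i=\chi\circ g_i$ for a generic element $g=(g_i)$ of the completely metrizable space $C(X,\mathbb{R})^{\mathbb{N}}$.

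For disjoint closed sets $V,V'$, the condition that some $g_i$ is negative on $V$ and greater than $1$ on $V'$ is open and dense. So is the condition $g_i(\alpha^jy)\notin Q$. Countably many such conditions give (i) and (ii).

For (iii), fix $k$ and a rational $d>\mdim(\alpha)$, and put
\[
N_g(n)=\max_{x\in X}\#\{(i,j): 1\le i\le k,\ 0\le j<n,\ g_i(\alpha^jx)\in Q\}.
\]
The set of $g$ such that $N_g(n)<dn$ for some $n$ is open, because $Q$ is closed and $X$ is compact. Since $N_g$ is subadditive, such a $g$ satisfies the inequality for all large $n$. It remains to show that this set is dense. Only $g_1,\dots,g_k$ matter, so we regard $g$ as a map into $\mathbb{R}^k$, with the maximum norm.

Let $\eta>0$ and $\mdim(\alpha)<d'<d$. Take a finite open cover $\mathcal{U}$ on whose members $g$ varies by less than $\eta$, and $\ell$ such that $m=\mathcal{D}(\bigvee_{j<\ell}\alpha^{-j}\mathcal{U})\le d'\ell$. Let $G(x)=(g(\alpha^jx))_{0\le j<\ell}\in\mathbb{R}^{k\ell}$. A partition of unity subordinate to a refinement of multiplicity $m+1$ gives a continuous map $G'$ with $\|G'-G\|<\eta$, whose range lies in a finite union of simplices of dimension at most $m$.

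Let $P$ be the projection of this union onto any $m+1$ coordinates. For $\delta=2^{-l^2}$, the set $Q$ is covered by $2^l$ intervals of length $\delta$, and $P$ is covered by $O(\delta^{-m})$ cubes of side $\delta$. Hence $Q^{m+1}-P$ has measure $O(2^{l(m+1)}\delta)$ for every $l$, so it is null. After adding a small generic vector to $G'$, we may therefore assume that at most $m$ coordinates of $G'(x)$ lie in $Q$, for every $x$.

Take $Z$ from (R) with $\gamma=(d-d')/2k$. Choose an open set $Z'\supset Z$ with $Z',\dots,\alpha^{\ell-1}Z'$ disjoint, and a continuous $\rho:X\to[0,1]$ which is supported in $Z'$ and equals $1$ on $Z$. Define
\[
g'(\alpha^jx)=g(\alpha^jx)+\rho(x)\bigl(G'(x)-G(x)\bigr)_j\qquad(x\in Z',\ 0\le j<\ell),
\]
and $g'=g$ elsewhere. Then $\|g'-g\|<\eta$. A complete passage through the tower over $Z$ contributes at most $m$ to the count, and an orbit segment contains at most two incomplete passages. So for large $n$,
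\[
N_{g'}(n)\le mn/\ell+2k\ell+k\gamma n<dn.\qedhere
\]
\end{proof}

Fix such functions, and put $E_k=C^*(1,h_1,\dots,h_k)$ and $E=\bigcup_kE_k$. Then $E$ is dense in $C(X)$. By functional calculus, any two disjoint closed sets are separated by a Urysohn function in $E$. For given $k$ and $j$, all functions in $E_k$ are constant on a common neighbourhood of $\alpha^jy$.

A \emph{cut function} is an $f\in E$ with $0\le f\le1$ which vanishes on a neighbourhood of $y$. We put
\[
K_f=\supp(1-f),\qquad C_{k,f}=C^*(E_k,uf)\subset A_y.
\]
The set $K_f$ can be made to lie in any neighbourhood of $y$. If $k\le k'$, $f\in E_{k'}$ and $f$ vanishes on $K_{f'}$, then $uf=(uf')f$, and so $C_{k,f}\subset C_{k',f'}$. Thus the algebras $C_{k,f}$ form a directed family, and their union is dense in $A_y$.

Let $C=C_{k,f}$. If we cut $\mathbb{Z}$ after each $j$ with $f(\alpha^jx)=0$, we obtain intervals of uniformly bounded length, and $\pi_x(C)$ is block diagonal with respect to them. In particular $uf$ is nilpotent. Let $r$ be the least positive integer with $f(\alpha^{-r}y)=0$. Restricting $\pi_y$ to the span of $\xi_0,\xi_{-1},\dots,\xi_{-r+1}$ gives a representation $\sigma:C\to M_r$, where the matrix unit $e_{ij}$, $0\le i,j<r$, takes $\xi_{-j}$ to $\xi_{-i}$. It is surjective, since $\sigma(uf)$ is a weighted shift with nonzero weights. Our building blocks for $A$ are the algebras
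\[
C^\circ=\{(c,F)\in C\oplus C(\mathbb{T},M_r): F(1)=\sigma(c)\}.
\]

\begin{lemma}\label{lem:rsh}
For $C=C_{k,f}$, the algebras $C$ and $C^\circ$ are RSH with finite dimensional base spaces. Given $k$ and $d>\mdim(\alpha)$, we have $\drr(C^\circ)\le d$ whenever $K_f$ lies in a sufficiently small neighbourhood of $y$.
\end{lemma}

\begin{proof}
Let $P_n\subset\mathbb{R}^{(k+1)n}$ be the compact set of arrays
\[
\bigl(h_1(\alpha^{-j}x),\dots,h_k(\alpha^{-j}x),f(\alpha^{-j}x)\bigr)_{0\le j<n},\qquad\text{where } f(x)=f(\alpha^{-n}x)=0.
\]
Let $P_n^0$ be the closed subset on which $f(\alpha^{-j}x)=0$ for some $0<j<n$. The restriction of $\pi_x|_C$ to the span of $\xi_0,\dots,\xi_{-n+1}$ depends only on the array, and does so continuously. This gives $*$-homomorphisms $C\to C(P_n,M_n)$. Let $C^{(n)}$ be the image of $C$ in $\bigoplus_{l\le n}C(P_l,M_l)$. Since the blocks have bounded length, $C^{(n)}\cong C$ for large $n$.

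At a point of $P_n^0$ the representation is a sum of shorter blocks. Hence
\[
C^{(n)}\subset C^{(n-1)}\oplus_{C(P_n^0,M_n)}C(P_n,M_n),
\]
and the kernel $I$ of $C^{(n)}\to C^{(n-1)}$ lies in $C_0(P_n\setminus P_n^0,M_n)$. At points of $P_n\setminus P_n^0$, the element $uf$ acts as a shift with positive weights. An intertwiner between two such representations preserves the kernel of $uf$, and therefore each basis line. It follows that these representations are irreducible and pairwise inequivalent. None of them vanishes on $I$, which contains the image of $(uf)^{n-1}$. By the Stone--Weierstrass theorem \cite[11.1.6]{Dix}, $I=C_0(P_n\setminus P_n^0,M_n)$, so the inclusion above is an equality. Thus $C$ is RSH, and one further pullback, with base space $\mathbb{T}$, gives $C^\circ$.

Now let $\mdim(\alpha)<d'<d$, and suppose that $K_f,\alpha K_f,\dots,\alpha^{m-1}K_f$ are disjoint. Then $r\ge m$, and $P_n$ is empty for $n<m$. For $n\ge m$, at most $2n/m$ of the values of $f$ in an array differ from $1$. If $m$ is large, Lemma~\ref{lem:h}(iii) shows that each point of $P_n$ has at most $d'n+2n/m\le dn$ irrational coordinates. So $P_n$ is covered by countably many affine subspaces of dimension at most $dn$, and $\dim P_n\le dn$ by the countable sum theorem. The circle contributes the ratio $1/r\le 1/m$, which is also at most $d$ for large $m$.
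\end{proof}

\begin{lemma}\label{lem:circle}
Let $C=C_{k,f}$, with $r$ and $\sigma$ as above. For every sufficiently small closed neighbourhood $L$ of $y$, the sets $L,\alpha^{-1}L,\dots,\alpha^{-r}L$ are disjoint and the following hold.
\begin{enumerate}
\item[\textup{(i)}] The formula $\theta(e_{ij}\otimes a)=u^{-i}au^j$ defines an injective $*$-homomorphism $\theta:M_r\otimes A[L]\to A$, and
\begin{equation}\label{eq:module}
c\,\theta(x)=\theta\bigl((\sigma(c)\otimes1)x\bigr)\qquad(c\in C,\ x\in M_r\otimes A[L]).
\end{equation}
If $a\in A[L]\cap A_y$, then $\theta(1\otimes a)\in A_y$. The same is true with $A\otimes D$ and $A_y\otimes D$ in place of $A$ and $A_y$, for any unital $D$.
\item[\textup{(ii)}] For each unitary $z\in1+A[L]$ there is a surjective $*$-homomorphism $\Theta_z:C^\circ\to C^*(C,z)$. It depends continuously on $z$ in the point-norm topology, and it is injective if $z$ has spectrum $\mathbb{T}$.
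\end{enumerate}
\end{lemma}

\begin{proof}
Choose a closed neighbourhood $L'$ of $y$ such that $L',\dots,\alpha^{-r}L'$ are disjoint and $f$ and the functions in $E_k$ are constant on each of them. Let $L\subset L'$ be so small that $L'\setminus L$ has nonempty interior.

We prove (i) for $L'$. Disjointness shows that $\theta$ is a $*$-homomorphism, and it is injective because $\theta(e_{00}\otimes a)=a$. For $a\in A[L']$, $g\in E_k$ and $0\le i<r$,
\begin{gather*}
g\,u^{-i}a=g(\alpha^{-i}y)u^{-i}a,\qquad (uf)\,u^{-i}a=f(\alpha^{-i}y)u^{-i+1}a,\\
(uf)^*u^{-i}a=f(\alpha^{-i-1}y)u^{-i-1}a.
\end{gather*}
As $f(y)=f(\alpha^{-r}y)=0$, this proves \eqref{eq:module}. It also shows that $u^{-i}au^i$ is a scalar multiple of $(uf)^{*i}a(uf)^i$, which gives the statement about $A_y$. The argument for $A\otimes D$ is identical.

For (ii), write $C^\circ=C+M_r\otimes C_0(\mathbb{T}\setminus\{1\})$, where $c\in C$ is paired with the constant function $\sigma(c)$. Define $\Theta_z$ to be the identity on $C$, and put $\Theta_z(b\otimes\varphi)=\theta(b\otimes\varphi(z))$. By \eqref{eq:module} this is a $*$-homomorphism, and it is clearly continuous in $z$. Since $\sigma$ is surjective, $C^\circ$ is generated by $C$ and $e_{00}\otimes(\id_{\mathbb{T}}-1)$. So the range is $C^*(C,z)$.

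Suppose that $c+\theta(x)=0$, with $c\in C$ and $x\in M_r\otimes A[L]$. Multiplying on the right by $\theta(1\otimes g)$, for a nonzero function $g$ supported in $L'\setminus L$, gives $\sigma(c)=0$. Then $cc^*=-c\,\theta(x^*)=0$, so $c=0$ and $x=0$. If $z$ has spectrum $\mathbb{T}$, then $\varphi\mapsto\varphi(z)$ is injective, and hence so is $\Theta_z$.
\end{proof}

For a cut function $f$, the element $u-f=(1-(uf)^*)u$ is invertible, since $uf$ is nilpotent. With $\beta=(1-f^2)^{1/2}$, we define
\[
v_f=u\bigl(f-\beta(u-f)^{-1}\beta\bigr),\qquad z_f=v_f^*u.
\]

\begin{lemma}\label{lem:v}
Let $f$ and $f'$ be cut functions.
\begin{enumerate}
\item[\textup{(i)}] $v_f$ is a unitary in $C^*(1,uf)$, and $z_f\in1+A[K_f]$.
\item[\textup{(ii)}] Every unitary $z\in A$ with $\|z-z_f\|<2$ has spectrum $\mathbb{T}$.
\item[\textup{(iii)}] $v_f+v_{f'}$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
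Put $G=(u-f)^{-1}$ and $w=f-\beta G\beta$. Then
\[
w^*w=f^2+\beta G^*\bigl[\beta^2-(u-f)^*f-f(u-f)\bigr]G\beta .
\]
The bracket equals $(u-f)^*(u-f)$, so $w^*w=f^2+\beta^2=1$. Replacing $u$ by $u^*$ gives $ww^*=1$. Since $1-f$ and $\beta$ are supported in $K_f$, we have $z_f=w^*\in1+A[K_f]$. With $T=uf$,
\begin{equation}\label{eq:char}
v_f=T-(1-TT^*)^{1/2}\Bigl(\sum_{n\ge0}T^{*n}\Bigr)(1-T^*T)^{1/2},
\end{equation}
where the sum is finite. This proves (i).

As $v_f\in A_y$, a unitary $z$ as in (ii) has $\ind[z]=\ind[z_f]=\ind[u]\ne0$. So $z$ is not an exponential, which proves (ii).

For (iii), cut $\mathbb{Z}$ after each $j$ with $f(\alpha^jy)=f'(\alpha^jy)=0$. Both functions vanish near $y$, so the lengths of the resulting intervals are bounded by some $R$. The operators $-\pi_y(v_f)$ and $-\pi_y(v_{f'})$ are block diagonal. Let $M$ and $M'$ be their blocks on one interval. By \eqref{eq:char}, these are real orthogonal matrices whose entries are nonnegative on and above the diagonal, nonpositive on the first subdiagonal, and zero further down.

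Consider the determinant of any matrix with this sign pattern. Only permutations $\tau$ with $\tau(j)\le j+1$ for all $j$ contribute, and these are products of disjoint cycles of the form $(i,i+1,\dots,j)$. Such a cycle has sign $(-1)^{j-i}$ and uses exactly $j-i$ subdiagonal entries. So every term of the determinant is nonnegative, and the determinant is an increasing function of the absolute values of the entries. Therefore
\[
\det(M+M')\ge\det M=1.
\]
The singular values of $M+M'$ are at most $2$, so $\|(M+M')^{-1}\|\le2^{R-1}$. Hence $\pi_y(v_f+v_{f'})$ is invertible, and so is $v_f+v_{f'}$.
\end{proof}

The next lemma is our version of Berg's technique. The neighbourhood $U$ is chosen before $f$ and $f'$.

\begin{lemma}\label{lem:berg}
Let $k\in\mathbb{N}$, let $f_0$ be a cut function, and let $\epsilon>0$. There is a neighbourhood $U$ of $y$ with the following property. For any cut functions $f,f'$ with $K_f,K_{f'}\subset U$, there is a unitary $t\in A_y$ which commutes with $C_{k,f_0}$ and satisfies
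\[
\|tv_ft^*-v_{f'}\|=\|t\,v_fz_{f'}\,t^*-u\|<\epsilon .
\]
\end{lemma}

\begin{proof}
Fix $n>\pi/\epsilon$ and integers $0=j_0<j_1<\dots<j_n=N$ with $f_0(\alpha^{j_l}y)=0$. Put $c_j=1-l/n$ for $j_l\le j<j_{l+1}$, and $c_N=0$. Let $U$ be a closed neighbourhood of $y$ such that $U,\alpha U,\dots,\alpha^{N+1}U$ are disjoint and $f_0$ and the functions in $E_k$ are constant on each of them.

Given $f$ and $f'$, the unitary $v_{f'}v_f^*=uz_{f'}^*z_fu^*$ lies in $A_y$ and in $1+A[\alpha U]$. By Lemma~\ref{lem:v}(iii), its spectrum does not contain $-1$. Hence
\[
v_{f'}v_f^*=e^{ia},\qquad a=a^*\in A_y\cap A[\alpha U],\qquad\|a\|\le\pi.
\]
The elements $a_j=u^jau^{-j}\in A[\alpha^{j+1}U]$, $0\le j\le N$, are mutually orthogonal. They lie in $A_y$, because $a_j=(ug)^ja(ug)^{*j}$ for any function $g$ which vanishes at $y$ and equals $1$ on $\alpha U\cup\dots\cup\alpha^NU$. Put
\[
b=\sum_{j=0}^{N-1}c_ja_j,\qquad t=e^{ib}.
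\]
Then $b$ commutes with $E_k$ and with $z_{f'}\in1+A[U]$. For $j<N$ we have $uf_0a_j=f_0(\alpha^{j+1}y)a_{j+1}u$ and $a_juf_0=f_0(\alpha^jy)a_ju$. Since $f_0(y)=0$,
\[
[uf_0,b]=\sum_{j=1}^N(c_{j-1}-c_j)f_0(\alpha^jy)a_ju.
\]
This vanishes, as $c_{j-1}\neq c_j$ only when $f_0(\alpha^jy)=0$. So $t$ commutes with $C_{k,f_0}$.

Finally, $ubu^*-b=b'-a$, where $b'=\sum_{j=1}^N(c_{j-1}-c_j)a_j$ has norm at most $\pi/n$. Thus $t^*ut=e^{ib'}e^{-ia}u$. Multiplying on the right by $z_{f'}^*$ gives
\[
t^*v_{f'}t=e^{ib'}e^{-ia}v_{f'}=e^{ib'}v_f .
\]
Hence $\|tv_ft^*-v_{f'}\|\le\pi/n<\epsilon$. The two norms in the statement agree because $u=v_{f'}z_{f'}$ and $t$ commutes with $z_{f'}$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\mathcal{F}\subset A$ be finite, let $\epsilon>0$, and let $C'=C_{k_0,f_0}$. There are an algebra $C=C_{k,f}\supset C'$ and a neighbourhood $U$ of $y$ such that, for every cut function $f'$ with $K_{f'}\subset U$, there is a unitary $t\in A_y$ commuting with $C'$ for which
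\[
\mathcal{F}\subset_\epsilon t\,C^*(C,z_{f'})\,t^*.
\]
If $d>\mdim(\alpha)$ is given, we may also arrange that $\drr(C^\circ)\le d$.
\end{lemma}

\begin{proof}
Choose $k\ge k_0$ such that $f_0\in E_k$ and each element of $\mathcal{F}$ is within $\epsilon/2$ of a finite sum $\sum_jg_ju^j$ with $g_j\in E_k$. Choose $\delta>0$ such that these sums change by less than $\epsilon/2$ when $u$ is replaced by a unitary within $\delta$ of it. Take $U$ from Lemma~\ref{lem:berg} for $k$, $f_0$ and $\delta$. Let $f$ be a cut function with $K_f\subset U$, where $K_f$ is so small that $f_0$ vanishes on it and the bound in Lemma~\ref{lem:rsh} applies. Given $f'$, take $t$ from Lemma~\ref{lem:berg}. Then $tC^*(C,z_{f'})t^*$ contains $E_k$ and the unitary $tv_fz_{f'}t^*$, which is within $\delta$ of $u$.
\end{proof}

\begin{theorem}\label{thm:ASH}
Let $\alpha$ be a minimal homeomorphism of an infinite compact metric space $X$, and let $y\in X$. There are increasing sequences of unital subalgebras $C_n=C_{k_n,f_n}\subset A_y$ and $B_n\subset A=C(X)\rtimes_\alpha\mathbb{Z}$, with dense unions in $A_y$ and $A$ respectively, such that $B_n\cong C_n^\circ$ and
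\[
\limsup_{n\to\infty}\drr(B_n)\le\mdim(\alpha).
\]
In particular, $A$ is an inductive limit of recursive subhomogeneous algebras with finite dimensional base spaces and unital injective connecting maps.
\end{theorem}

\begin{proof}
Let $(x_j)$ and $(x_j')$ be dense sequences in $A$ and $A_y$. We construct by induction:
\begin{itemize}
\item algebras $C_n=C_{k_n,f_n}$, increasing in $n$, with neighbourhoods $L_n$ as in Lemma~\ref{lem:circle};
\item unitaries $z_n=z_{f_n'}$ with $K_{f_n'}$ in the interior of $L_n$, and unitaries $s_n\in A$, giving maps $\iota_n=\Ad(s_n)\circ\Theta_{z_n}:C_n^\circ\to A$;
\item finite generating sets $\mathcal{G}_n\subset C_n^\circ$, and unital injective $*$-homomorphisms $\phi_n:C_n^\circ\to C_{n+1}^\circ$ with $\phi_n(\mathcal{G}_n)\subset\mathcal{G}_{n+1}$.
\end{itemize}
The maps $\iota_n$ are injective by Lemmas~\ref{lem:circle} and~\ref{lem:v}(ii). We require that
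\begin{enumerate}
\item[(a)] $\|\iota_{n+1}\phi_n(x)-\iota_n(x)\|<2^{-n}$ for $x\in\mathcal{G}_n$,
\item[(b)] $\{x_1,\dots,x_n\}\subset_{1/n}\iota_{n+1}(\mathcal{G}_{n+1})$ and $\{x_1',\dots,x_n'\}\subset_{1/n}C_{n+1}$,
\item[(c)] $\drr(C_{n+1}^\circ)\le\mdim(\alpha)+1/n$.
\end{enumerate}
The data for $n=1$ are arbitrary. Suppose that those for $n$ have been chosen. Take $0<\eta<1/(2n)$ such that $\|\Theta_z(x)-\Theta_{z_n}(x)\|<2^{-n}$ for all $x\in\mathcal{G}_n$ and all unitaries $z\in1+A[L_n]$ with $\|z-z_n\|<2\eta$. Let $g\in E$, $0\le g\le1$, be supported in $L_n$ and equal to $1$ on $K_{f_n'}$. Choose an algebra $C'$ from our directed family which contains $C_n$ and $g$ and satisfies $\{x_1',\dots,x_n'\}\subset_{1/n}C'$.

Apply Lemma~\ref{lem:local} to $C'$, $\eta$ and
\[
\mathcal{F}=\{z_n-1,\ s_n^*x_1s_n,\ \dots,\ s_n^*x_ns_n\}
\]
to obtain $C_{n+1}$ satisfying (c), together with a neighbourhood $U$. Next choose $L_{n+1}\subset U$, then $f_{n+1}'$, and then the unitary $t$ provided by that lemma. The algebra $B=tC^*(C_{n+1},z_{n+1})t^*$ contains $C'$, and $\mathcal{F}\subset_\eta B$.

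Take $b\in B$ within $\eta$ of $z_n-1$. As $g(z_n-1)g=z_n-1$, the element $1+gbg$ is within $\eta$ of $z_n$. Its polar part is a unitary
\[
z\in B\cap(1+A[L_n]),\qquad\|z-z_n\|<2\eta.
\]
By Lemma~\ref{lem:v}(ii), $z$ has spectrum $\mathbb{T}$. So $\Theta_z$ embeds $C_n^\circ$ into $C^*(C_n,z)\subset B$. Put $s_{n+1}=s_nt$. Then $\iota_{n+1}$ has range $s_nBs_n^*$, and
\[
\phi_n=\iota_{n+1}^{-1}\circ\Ad(s_n)\circ\Theta_z
\]
is defined and satisfies (a). Any sufficiently large $\mathcal{G}_{n+1}$ satisfies (b). This completes the induction.

By (a), the limits $\psi_n=\lim_m\iota_m\phi_{m-1}\cdots\phi_n$ exist on $\mathcal{G}_n$, and hence on all of $C_n^\circ$. They are isometric unital $*$-homomorphisms with $\psi_{n+1}\phi_n=\psi_n$, and $\|\psi_n(x)-\iota_n(x)\|\le2^{1-n}$ for $x\in\mathcal{G}_n$. So the algebras $B_n=\psi_n(C_n^\circ)$ increase. Both unions are dense by (b), and the remaining assertions follow from (c) and Lemma~\ref{lem:rsh}.
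\end{proof}

Iterating Lemma~\ref{lem:berg} inside $A_y$ produces maps in the opposite direction.

\begin{theorem}\label{thm:retract}
For every $k$ and every cut function $f_0$, there is a unital injective $*$-homomorphism $\psi:A\to A_y$ which is the identity on $C_{k,f_0}$ and whose restriction to $A_y$ is approximately inner.
\end{theorem}

\begin{proof}
Let $U_n$ be given by Lemma~\ref{lem:berg} for $k+n$, $f_0$ and $2^{-n}$. We may assume that these sets decrease and that their diameters tend to zero. Choose cut functions $f_n$ with $K_{f_n}\subset U_n$. We obtain unitaries $t_n\in A_y$, commuting with $C_{k+n,f_0}$, such that $\|t_n^*v_{f_{n+1}}t_n-v_{f_n}\|<2^{-n}$. Put $\gamma_n=\Ad(t_1^*\cdots t_{n-1}^*)$.

The sequence $\gamma_n(v_{f_n})$ is Cauchy, so it converges to a unitary $w\in A_y$. For $g\in E$ the sequence $\gamma_n(g)$ is eventually constant. Hence $\gamma_n$ converges pointwise on $C(X)$ to a unital $*$-homomorphism $\psi_0$. For large $n$, a function $g\in E$ is constant on $U_n$, so it commutes with $z_{f_n}$ and $v_{f_n}gv_{f_n}^*=g\circ\alpha^{-1}$. Therefore $w\psi_0(g)w^*=\psi_0(g\circ\alpha^{-1})$. So $\psi_0$ extends to $\psi:A\to A_y$ with $\psi(u)=w$, and $\psi$ is injective since $A$ is simple.

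If $f$ is a cut function, then $uf=v_{f_n}f$ for large $n$, and so $\psi(uf)=\lim_n\gamma_n(uf)$. Thus $\psi=\lim_n\gamma_n$ on $A_y$. Each $\gamma_n$ is inner and fixes $C_{k,f_0}$.
\end{proof}

We turn to tracial approximation. In the rest of this section, $D$ is a simple unital $C^*$-algebra, and we write $\mathcal{A}=A\otimes D$ and $\mathcal{A}_y=A_y\otimes D$. Both are simple. The next lemma is standard.

\begin{lemma}\label{lem:small}
For every nonzero $c\in\mathcal{A}_+$ and $n\in\mathbb{N}$, there is an open neighbourhood $W$ of $y$ such that $g^{\oplus n}\precsim c$ for all $g\in C(X)_+$ supported in $W$.
\end{lemma}

\begin{proof}
Let $\Phi:\mathcal{A}\to C(X,D)$ be the faithful conditional expectation. After scaling, $\|\Phi(c)\|=1$, and $b=\Phi(c)(x)$ has norm $1$ for some $x$. Approximate $c$ by a finite sum $\sum_jc_ju^j$. Since $x$ is not periodic, a function $0\le h\le1$ with $h(x)=1$ and small enough support satisfies $\|hch-h^2\otimes b\|<1/2$. For the nonzero elements $h'=(h^2-3/4)_+$ and $b'=(b-3/4)_+$ we get
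\[
h'\otimes b'\precsim(h^2\otimes b-1/2)_+\precsim c.
\]
As $D$ is simple, $1_D\precsim(b')^{\oplus m}$ for some $m$. By minimality, $y$ has a neighbourhood $W$ with $mn$ disjoint translates inside $\{h'>0\}$. Then $g^{\oplus n}\precsim(g\otimes b')^{\oplus mn}\precsim h'\otimes b'$ for $g$ as in the statement.
\end{proof}

The following two lemmas take the place of Lemmas~4.1 and~4.4 of \cite{SW}.

\begin{lemma}\label{lem:q}
Suppose that $\mathcal{A}$ has property \textup{(SP)}. For every closed neighbourhood $L$ of $y$ there are a closed neighbourhood $K\subset L$ of $y$ and a projection $q\in\mathcal{A}_y\cap\mathcal{A}[L]$ such that $qb=b$ for all $b\in A[K]$.
\end{lemma}

\begin{proof}
Choose a nonzero positive $g_0\in E$ supported in $L\setminus\{y\}$, and a nonzero projection $q_0\in\overline{g_0\mathcal{A}g_0}$. By Lemma~\ref{lem:small} there is $g\in E$ with $0\le g\le1$, supported in $L$ and equal to $1$ on a closed neighbourhood $K$ of $y$, such that $gg_0=0$ and $g\precsim q_0$. So there is $e\in\mathcal{A}$ with $e^*e=(2g-1)_+$ and $q_0e=e$. Applying $\psi\otimes\id_D$, where $\psi$ is as in Theorem~\ref{thm:retract} and fixes $g$ and $g_0$, we may assume that $q_0,e\in\mathcal{A}_y$. Both elements lie in $\mathcal{A}[L]$, and $eq_0=0$.

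For $b\in A[K]$ we have $e^*eb=b$, $e^*b=0$ and $e^2=0$. Thus $e-e^*$ takes $b$ to $eb$ and $eb$ to $-b$. The unitary $s=\exp(\frac\pi2(e-e^*))$ therefore satisfies $sb=eb$. The projection $q=s^*q_0s$ lies in $\mathcal{A}_y\cap\mathcal{A}[L]$, and $qb=s^*q_0eb=s^*eb=b$.
\end{proof}

\begin{lemma}\label{lem:p}
Suppose that $D\cong D^{\otimes\infty}$ and that $\mathcal{A}$ has property \textup{(SP)}. For every finite $\mathcal{F}\subset\mathcal{A}$, $\epsilon>0$ and nonzero $c\in\mathcal{A}_+$, there is a nonzero projection $p\in\mathcal{A}_y$ such that
\begin{enumerate}
\item[\textup{(i)}] $\|[p,a]\|<\epsilon$ for $a\in\mathcal{F}$,
\item[\textup{(ii)}] $p\mathcal{F}p\subset_\epsilon p\mathcal{A}_yp$,
\item[\textup{(iii)}] $1-p\precsim c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=D_0\otimes D_1$, where $D_1\cong D$ and $\mathcal{F}$ is within $\epsilon/4$ of finite sums of elementary tensors in $A\otimes D_0$. Apply Lemma~\ref{lem:local} to the first factors of these tensors, with a small enough tolerance. We obtain $C$ and $U$ such that, for each cut function $f'$ with $K_{f'}\subset U$, there is a unitary $t\in A_y$ with
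\begin{equation}\label{eq:approx}
\mathcal{F}\subset_{\epsilon/2}t\bigl(C^*(C,z_{f'})\otimes D_0\bigr)t^*.
\end{equation}
Let $r$ be the matrix size associated with $C$, and take $W$ from Lemma~\ref{lem:small} for $c$ and $r$. Choose $L\subset U\cap W$ as in Lemma~\ref{lem:circle}. Lemma~\ref{lem:q}, applied to $A\otimes D_1$, gives $K\subset L$ and a projection $q\in A_y\otimes D_1$. Now choose $f'$ with $K_{f'}\subset K$, and then $t$. Put
\[
p_0=1-\theta(1\otimes q),\qquad p=tp_0t^*.
\]
By Lemma~\ref{lem:circle}(i), $p_0$ lies in $\mathcal{A}_y$ and commutes with $C$. It also commutes with $D_0$. It is nonzero, since it fixes the functions supported in $\alpha^{-r}L$. Since $q$ is a unit for $z_{f'}-1$, we have $p_0z_{f'}=z_{f'}p_0=p_0$. So $p_0$ commutes with $C^*(C,z_{f'})\otimes D_0$ and compresses this algebra into $p_0(C\otimes D_0)\subset\mathcal{A}_y$. As $t\in A_y$, (i) and (ii) follow from \eqref{eq:approx}.

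Finally, $1-p$ is a sum of $r$ orthogonal projections equivalent to $q$, and $q\le g$ for any positive function $g$ which is supported in $W$ and equals $1$ on $L$. This gives (iii).
\end{proof}

\begin{theorem}\label{thm:TAS}
Let $\alpha$ be a minimal homeomorphism of an infinite compact metric space $X$, and let $y\in X$. Let $\mathcal{S}$ be a class of separable unital $C^*$-algebras, and let $D$ be a simple unital $C^*$-algebra.
\begin{enumerate}
\item[\textup{(i)}] If $A\otimes D$ is \textup{TA}$\mathcal{S}$, then $A_y\otimes D$ is \textup{TA}$\mathcal{S}$.
\item[\textup{(ii)}] Suppose that $\mathcal{S}$ is closed under unital hereditary subalgebras, that $D\cong D^{\otimes\infty}$ (for instance $D=\mathbb{C}$), and that $A\otimes D$ has property \textup{(SP)}. If $A_y\otimes D$ is \textup{TA}$\mathcal{S}$, then $A\otimes D$ is \textup{TA}$\mathcal{S}$.
\end{enumerate}
\end{theorem}

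\begin{proof}
(i) Let $\mathcal{F}\subset\mathcal{A}_y$ be finite, let $\epsilon>0$, and let $c\in\mathcal{A}_y$ be positive of norm one. After a small perturbation, we may assume that $\mathcal{F}\subset C\otimes D$ for some $C=C_{k,f}$ such that $C\otimes D$ contains a positive element $c'$ with $\|c-c'\|<1/2$. Then $c_0=(c'-1/2)_+$ is nonzero, and $c_0\precsim c$ in $\mathcal{A}_y$. Choose a subalgebra $S\subset\mathcal{A}$ in $\mathcal{S}$ for the data $\mathcal{F}$, $\epsilon$, $c_0$. Let $\psi$ be as in Theorem~\ref{thm:retract}. The map $\psi\otimes\id_D:\mathcal{A}\to\mathcal{A}_y$ is unital and injective, and it fixes $\mathcal{F}$ and $c_0$. So the image of $S$ has the required properties in $\mathcal{A}_y$.

(ii) We argue as in \cite[Lemma~4.4]{HLP}. Let $\mathcal{F}\subset\mathcal{A}$, $\epsilon$ and $c$ be given. Since $\mathcal{A}$ is simple, unital and infinite dimensional, $\overline{c\mathcal{A}c}$ contains orthogonal nonzero positive elements $c_1,c_2$. Take $p$ from Lemma~\ref{lem:p} for $\mathcal{F}$, $\epsilon/8$ and $c_1$. For $a\in\mathcal{F}$, choose $a'\in p\mathcal{A}_yp$ within $\epsilon/8$ of $pap$. By Lemma~\ref{lem:small} there is a nonzero $g\in C(X)_+$ with $g\precsim c_2$. Since $\mathcal{A}_y$ is simple, there is $x\in\mathcal{A}_y$ such that $c'=pxgx^*p$ is nonzero, and $c'\precsim c_2$.

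The corner $p\mathcal{A}_yp$ is TA$\mathcal{S}$. So it contains an algebra $S\in\mathcal{S}$ whose unit $e$ satisfies $\|[e,a']\|<\epsilon/8$, $\dist(ea'e,S)<\epsilon/8$ and $p-e\precsim c'$. Then $\|[e,a]\|<\epsilon$ and $\dist(eae,S)<\epsilon$ for $a\in\mathcal{F}$, and
\[
1-e=(1-p)+(p-e)\precsim c_1+c_2\precsim c.\qedhere
\]
\end{proof}

\section{Dimension growth. Outlook.}\label{sec:outlook}

A subhomogeneous algebra of finite topological dimension has finite decomposition rank \cite{Win04}. Theorem~\ref{thm:ASH} therefore shows that the crossed product by any minimal homeomorphism has locally finite decomposition rank, and hence locally finite nuclear dimension. Results with this hypothesis, such as Winter's $\mathcal{Z}$-stability theorem \cite{Win12}, now apply to $A$ directly.

The dimension bound cannot be improved for any system. This is the only place where we rely on the preprint \cite{OAI}.

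\begin{corollary}\label{cor:optimal}
The mean dimension of $\alpha$ is the minimum of $\liminf_n\drr(B_n)$ over all increasing sequences of unital RSH subalgebras $B_n\subset A$ with dense union. In particular, $\drr(B_n)\to\mdim(\alpha)$ in Theorem~\ref{thm:ASH}.
\end{corollary}

\begin{proof}
Let $\rc$ denote the radius of comparison. Toms proved that $\rc(B)\le\frac12\drr(B)$ for separable RSH algebras $B$ \cite{Toms}. For any sequence as in the statement, $\rc(A)\le\liminf_n\rc(B_n)$ by \cite[Section~3.2]{BRTTW}. The main theorem of \cite{OAI} states that $\rc(A)=\frac12\mdim(\alpha)$, including when this value is infinite. Hence $\mdim(\alpha)\le\liminf_n\drr(B_n)$, and Theorem~\ref{thm:ASH} gives a sequence attaining the bound.
\end{proof}

Without \cite{OAI}, the same argument gives a new proof of Niu's inequality $\rc(A)\le\frac12\mdim(\alpha)$ \cite{Niu}.

The hypothesis of \cite[Theorem~4.6]{SW} asks for some point $y$ at which the subalgebra is well behaved. The choice of point turns out never to matter.

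\begin{corollary}
For any $y,y'\in X$, the algebras $A_y$ and $A_{y'}$ are isomorphic.
\end{corollary}

\begin{proof}
Let $\psi:A\to A_y$ and $\psi':A\to A_{y'}$ be given by Theorem~\ref{thm:retract}, and write $\psi'|_{A_{y'}}=\lim_n\Ad(s_n)$. For $C=C_{k,f}\subset A_y$, minimality gives $j$ with $f(\alpha^{-j}y')=0$. Then $u^jCu^{-j}\subset A_{y'}$, so $\psi'|_C=\lim_n\Ad(\psi'(u)^{-j}s_nu^j)|_C$. Thus $\psi'|_{A_y}$ is approximately unitarily equivalent in $A$ to the inclusion. It follows that $\psi\psi'|_{A_y}$ is approximately unitarily equivalent in $A_y$ to $\psi|_{A_y}$, and hence to the identity. By symmetry, $\psi'\psi|_{A_{y'}}$ is approximately inner. Elliott's intertwining argument \cite[Corollary~2.3.4]{Ror02} now gives an isomorphism.
\end{proof}

The algebra $A\otimes M_{q^\infty}$ always has property (SP); see the proof of \cite[Lemma~4.5]{SW}. So Theorem~\ref{thm:TAS} contains the main theorem of \cite{SW} and adds its converse. By Lemma~\ref{lem:small}, the hypothesis (SP) also holds whenever $A_y\otimes D$ has (SP). This covers the tracial rank zero case treated in \cite{HLP}. In general, however, the hypothesis is needed.

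\begin{example}
Let $\alpha$ be a minimal diffeomorphism of $S^3$ \cite{FH}, and let $D$ be $\mathbb{C}$ or $\mathcal{Z}$. Then $A\otimes D\cong A$ \cite{TW}, and $A$ has no projections other than $0$ and $1$ \cite[Section~5]{Con}. Having no fixed points, $\alpha$ has degree one, so the Pimsner--Voiculescu sequence gives $K_1(A)\cong\mathbb{Z}^2$. By Theorem~\ref{thm:retract}, the map $K_1(A_y)\to K_1(A)$ is injective. Its image lies in the kernel of the surjection $\ind$, so $K_1(A_y\otimes D)\cong K_1(A_y)$ is cyclic.

Let $\mathcal{S}$ consist of the unital hereditary subalgebras of $A_y\otimes D$. Up to isomorphism, its only nonzero member is $A_y\otimes D$, which is trivially TA$\mathcal{S}$. Suppose that $A\otimes D$ were TA$\mathcal{S}$. Taking $c$ noninvertible in the definition forces $p=1$. So every finite subset of $A\otimes D$ would be approximately contained in a unital copy of $A_y\otimes D$. Then any two elements of $K_1(A\otimes D)\cong\mathbb{Z}^2$ would lie in a cyclic subgroup, which is false.
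\end{example}

We do not know whether the crossed product of every free minimal action of $\mathbb{Z}^d$, $d\ge2$, is ASH. The formula relating the radius of comparison to mean dimension holds for these actions \cite{EN26}, so the expected dimension growth is again the mean dimension. Our proof does not extend as it stands, because Lemma~\ref{lem:v} uses the linear order of an orbit. Even for $\mathbb{Z}$, Theorem~\ref{thm:ASH} is a structure theorem and does not classify the algebras of positive mean dimension. A natural next question is whether the isomorphism class of $A_y$ determines that of $A$.

\end{document}
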